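\documentclass[11pt]{article}
\usepackage{times,fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathrm{E}}
\newcommand{\OPT}{\textsc{Opt}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\nx}{\operatorname{next}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\sse}{\subseteq}

\title{Doubly Logarithmic Approximation and Hardness for the\\ Non-Single-minded Highway Problem with Limited Supply}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the {\em non-single-minded highway problem}. A seller owns the $m$ edges of a path, each in limited supply, and each of $n$ customers has an arbitrary value for every interval of edges. The seller prices the edges and gives each customer at most one interval that she can afford, so as to maximize profit. The known approximation guarantees are logarithmic, even with unlimited supply, and the known lower bound is APX-hardness.

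We show that the approximability of this problem is $(\log\log N)^{\Theta(1)}$, where $N=m+n$. We give a randomized polynomial-time $O((\log\log N)^4)$-approximation for {\em arbitrary valuations and arbitrary supplies}. Conversely, the problem is NP-hard to approximate within any constant, and it has no $o(\log\log N/\log\log\log N)$-approximation unless NP has randomized quasi-polynomial-time algorithms. The algorithm uses a black-box reduction from limited to unlimited supply, a version of which applies to general combinatorial auctions.
\end{abstract}

\section{Introduction}

In profit maximization by item pricing, a seller sets one price per item and sells bundles to customers who can afford them. The {\em highway problem} of Guruswami et al.~\cite{GHKKKM05} is among the most studied cases. The items are the edges of a path, such as road segments or consecutive time slots, and the bundles are intervals. When every customer is {\em single-minded}, that is, wants one fixed interval, the problem has a PTAS, both with unlimited supply~\cite{GR11} and with limited supply~\cite{GW19}.

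Customers often have alternatives, however. A job can run at several times, and what its owner will pay depends on the time. Elbassioni, Fouz and Swamy~\cite{EFS} formulated the {\em non-single-minded highway problem} to capture this. They gave an $O(\log c_{\max})$-approximation, where $c_{\max}\le n$ is the largest supply, and an $O(\log m)$-approximation when supply is unlimited or valuations are subadditive. They also observed that the problem is APX-hard. To our knowledge these remain the best bounds for arbitrary valuations. Each logarithm is inherent in its method. The first algorithm is compared with the optimal social welfare, and the second uses only one layer of a recursive bisection of the path.

\medskip\noindent{\bf Our results.\ }
We determine the approximability of the problem up to the exponent of $\log\log N$, where $N=m+n$.

\begin{theorem}\label{t-alg}
There is a randomized polynomial-time $O((\log\log N)^4)$-approximation algorithm for the non-single-minded highway problem with arbitrary valuations and arbitrary supplies.
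\end{theorem}

As a function of the instance size, this improves exponentially on both guarantees of~\cite{EFS}. The ratio is $O((\log\log m)^4)$ whenever $n\le 2^{\mathrm{polylog}\,m}$. The doubly logarithmic dependence cannot be removed.

\begin{theorem}\label{t-hard}
The following hold even if supply is unlimited and the intervals of positive value form a laminar family.

\noindent (i) For every sufficiently large constant $k$, the problem is NP-hard to approximate within $\Omega(\log k)$ when each customer has positive value for at most $k$ intervals. In particular, it has no constant-factor approximation unless P $=$ NP.

\noindent (ii) There is no randomized $o(\log\log N/\log\log\log N)$-approximation algorithm unless NP has randomized quasi-polynomial-time algorithms.
\end{theorem}

As in~\cite[Section 4]{EFS}, a valuation here is an arbitrary nonnegative function on intervals. The valuations in Theorem~\ref{t-hard} are not monotone. We leave open the exact exponent, which lies between $1$ and $4$.

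Supplies are handled by a reduction that is not specific to paths. Call a customer {\em $k$-minded} if she lists at most $k$ bundles, each with a value, and can be given only a listed bundle.

\begin{theorem}\label{t-red}
Consider a class of instances closed under deleting listed bundles, with a $\beta$-approximation algorithm for unlimited supply. Then the limited-supply problem has

\noindent (i) an $O(\beta+\log\log N)$-approximation, if the bundles are intervals of a path;

\noindent (ii) an $O(\beta+\alpha\log 2k)$-approximation, for any bundles, if customers are $k$-minded and some polynomial-time algorithm verifies an integrality gap of $\alpha$ for the welfare LP.
\end{theorem}

The unlimited-supply algorithm (Section~\ref{s-alg}) has three ingredients. First, we solve an LP for solutions made of disjoint pieces. If its value is small, its dual tells us how to stretch the path so that no short region holds much profit. Second, since short regions can now be discarded, pricing reduces to labeling a tree with polylogarithmically many labels per node. Third, we round an LP for this labeling problem. The standard analysis of such LPs loses the {\em depth} of the tree, which would give a nearly logarithmic ratio again. We let each node resample part of its history before deciding whom to serve. The loss is then polylogarithmic in the depth and the number of labels, apart from an additive error that the stretching makes negligible (Lemma~\ref{l-round}).

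Theorem~\ref{t-red} is proved in Section~\ref{s-supply} and Theorem~\ref{t-hard} in Section~\ref{s-hard}.

\medskip\noindent{\bf Related work.\ }
The closest work is~\cite{EFS}. We use its rounding of the welfare LP, and its view of the customers' dual variables as vouchers. Using dual prices of the welfare LP at a geometric sequence of scales goes back to Cheung and Swamy~\cite{CS08}. Recursive bisection was used for highway pricing by Balcan and Blum~\cite{BB07}, and decompositions of polylogarithmic degree by Gamzu and Segev~\cite{GS10}. The APX-hardness above comes from Max-Buy pricing~\cite{AFMZ04}. Friggstad and Mahboub~\cite{FM19} study limited supply for single-minded customers with bundles of size two.

Our LP over histories, its top-down sampling and the use of second moments come from work on group and directed Steiner trees~\cite{GKR00,GLL19}; see also~\cite{BLR25}. Replacing a history by another with the same last label appears in~\cite{HY26,BN26}, where it keeps a search polynomial. We use it to reduce variance. The recurrence in our hardness proof follows Halperin and Krauthgamer~\cite{HK03}. The new difficulty is that pricing has no connectivity constraint to make an early decision binding later.

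\section{Problem definition and preliminaries}\label{s-prelim}

\paragraph{The non-single-minded highway problem.}
Edge $e$ has an integer supply $c_e$, and customer $j$ has a value $v_j(I)\ge0$ for each interval $I$. A solution consists of prices $p_e\ge 0$ and at most one interval $I_j$ per customer, such that $p(I_j):=\sum_{e\in I_j}p_e\le v_j(I_j)$ and each edge $e$ is used at most $c_e$ times. Its profit is $\sum_jp(I_j)$, and $\OPT$ is the maximum profit. Guarantees of randomized algorithms are in expectation.

An {\em option} is a pair $o=(j,I_o)$ with $v_o:=v_j(I_o)>0$ that uses no edge of zero supply. We scale so that the largest value of an option is $V=4n$. Selling that option alone shows $\OPT\ge V$. This is an $n$-approximation, so we may assume that $N$ exceeds any fixed constant. Logarithms are binary, and
\[
\lambda=\log N,\qquad L=1+\lfloor\log 4n\rfloor,\qquad G=1+\lfloor\log m\rfloor .
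\]

The {\em bisection} of an interval $R$ takes $R$ as a {\em piece}, calls a middle edge its {\em center}, and recurses on both sides of the center. The pieces form at most $G$ layers, and those in one layer are disjoint. Each interval $I\sse R$ belongs to exactly one piece, namely the piece that contains $I$ and whose center lies in $I$.

\paragraph{An LP relaxation.}
For a vector $x$ indexed by options, let $\load_e(x)=\sum_{o:e\in I_o}x_o$. The feasible region of the welfare LP is
\begin{equation}\tag{P1}\label{P1}
x\ge0,\qquad \sum_{o\text{ of }j}x_o\le 1\quad\forall j,\qquad \load(x)\le c .
\end{equation}

\begin{lemma}[{\cite[Lemma 2.4 and Theorem 3.8]{EFS}, using \cite{CV02}}]\label{l-efs}
Given an algorithm verifying an integrality gap of $\alpha$ for \eqref{P1}, any feasible $x$ can be rounded in polynomial time to a random integer solution that contains each option $o$ with probability between $x_o/\alpha$ and $x_o$. On a path one can take $\alpha=O(1)$.
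\end{lemma}

A {\em local solution} $\sigma$ consists of an interval $O_\sigma$, prices on its edges, and a random feasible allocation of subintervals of $O_\sigma$ that can be sampled efficiently.

\begin{lemma}\label{l-local}
Suppose local solutions have weights $x_\sigma\geq 0$ with $\sum_{\sigma:e\in O_\sigma}x_\sigma\le1$ for every $e$ and $\sum_\sigma x_\sigma\Pr[\sigma\text{ serves }j]\le1$ for every $j$. Then we can obtain expected profit at least $\frac18\sum_\sigma x_\sigma\E[\text{profit of }\sigma]$.
\end{lemma}
\begin{proof}
Independently pick each $\sigma$ with probability $x_\sigma/4$ and sample its allocation. Keep a picked $\sigma$ if no other picked solution contains the leftmost edge of $O_\sigma$. The kept intervals are disjoint. Make a sale of a kept $\sigma$ if no other picked solution serves the same customer. Given that $\sigma$ is picked, and given its allocation, each of the two tests fails with probability at most $1/4$.
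\end{proof}

\section{The main algorithm}\label{s-alg}

In this section supply is unlimited. A {\em request} is a pair $r=(j,q)$ of a customer and a {\em level} $q\in\{0,\dots,L-1\}$. Its weight is $w_r=2^q$, and $I$ is {\em acceptable} for $r$ if $v_j(I)\ge 2^q$. We seek prices under which a heavy set of requests have acceptable intervals of price $\Theta(w_r)$.

\paragraph{Stretching the path.}
An {\em offer} $\sigma=(e,O,q)$ consists of an interval $O$, an edge $e\in O$ and a level $q$. It {\em reaches} $(j,q)$ if some acceptable $I$ satisfies $e\in I\sse O$. With a variable $y_{\sigma j}$ whenever $\sigma$ reaches a request of $j$, consider
\begin{equation}\tag{P2}\label{P2}
\max\sum_{\sigma,j}2^{q_\sigma}y_{\sigma j}\quad\text{s.t.}\quad 0\le y_{\sigma j}\le x_\sigma,\quad \sum_\sigma y_{\sigma j}\le1\ \ \forall j,\quad \sum_{\sigma:e\in O_\sigma}x_\sigma\le1\ \ \forall e,\quad x\ge 0 .
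\end{equation}
Let $W>0$ be its value. An offer with $x_\sigma>0$ gives a local solution: price $e$ at $2^q$ and serve each $j$ with probability $y_{\sigma j}/x_\sigma$. So Lemma~\ref{l-local} yields profit $W/8$. By duality there are $\gamma_e,\delta_j\ge0$ with $\sum_e\gamma_e+\sum_j\delta_j=W$ and
\begin{equation}\label{e-dual}
\sum_{j:\,\sigma\text{ reaches }(j,q)}\max\{2^q-\delta_j,0\}\le\gamma(O)\qquad\text{for every }\sigma=(e,O,q).
\end{equation}

Delete every request $(j,q)$ with $2^q<2\delta_j$. Let $b$ be the power of two in $[\lambda^5,2\lambda^5)$. Subdivide each edge $e$ into $b(1+\lfloor m\gamma_e/W\rfloor)$ edges, and subdivide the last edge further until the total length $m'\le4bm$ is a power of two. Acceptable intervals are carried along, so each has length at least $b$. Prices can be moved between the two paths without changing the price of any acceptable interval. From now on we work on the stretched path.

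\paragraph{Trees and labels.}
For $0\le\rho<\log b$, let $\T_\rho$ consist of the dyadic intervals of lengths $2^\rho,2^\rho b,2^\rho b^2,\dots$, ordered by inclusion below an artificial root. Its depth is at most $H=1+\lfloor\log_bm'\rfloor=O(\lambda)$. Each internal node $D$ other than the root has $b$ children. Let $e_D$ be the last edge of its left half. A {\em block} of $D$ is a possibly empty set of consecutive children, identified with their union.

We give each node $D$ a {\em label} and a {\em toll} $t_D\ge0$. Let $T(D)$ be the total toll of $D$ and its descendants. For a block $A$, let $T(A)$ be the sum of $T$ over the children in $A$. A label imposes conditions on tolls and allows certain {\em choices}, each of which {\em covers} some requests. The empty choice, covering nothing, is always allowed.
\begin{itemize}
\item The {\em idle} label requires $t_D=0$ and allows only the empty choice. The root and the leaves are idle.
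\item A {\em flat} label $(q,C,O)$ has a level $q$ and blocks $C\sse O$. It requires
\begin{equation}\label{e-flat}
t_D+T(C)\ge2^{q-1},\qquad t_D+T(O)\le2^{q+2},\qquad T(D')\le 2^q/H
\end{equation}
for all nodes $D'$ in or below $C$. Its one nonempty choice covers the level-$q$ requests that have an acceptable $I$ with $C\cup\{e_D\}\sse I\sse O$.
\item A {\em stair} label $(q^-,q^+,O)$ has levels $q^-\le q^+$ and a block $O$. It requires
\begin{equation}\label{e-stair}
t_D=2^{q^++1},\qquad T(O)\le2^{q^-}.
\end{equation}
A choice is a {\em staircase}: it selects some levels $q\in[q^-,q^+]$ and edges $f_q\in O$ whose positions strictly increase, or strictly decrease, with $q$. It covers $(j,q)$ if $q$ is selected and some acceptable $I\sse O$ contains $f_q$ but no $f_{q'}$ with $q'>q$.
\end{itemize}
We use idle labels together with only one of the other two kinds. A node has at most $Q=b^5$ labels.

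\paragraph{An LP over histories.}
A {\em history} $h$ at $D$ is a labeling of the path from the root to $D$. Write $g\preceq h$ if $g$ is a prefix of $h$, possibly equal to it. A {\em fractional labeling} consists of the following.
\begin{itemize}
\item Numbers $x(h)\ge0$, equal to $1$ at the root, such that for each $h$ at $D$ and each child $D'$ of $D$, the extensions of $h$ to $D'$ have total $x$-value $x(h)$.
\item For each $h$, a distribution $\mu_h$ over the choices of its last label, and numbers $z_r(h)$ with $0\le z_r(h)\le\Pr_{\mu_h}[r\text{ is covered}]$ such that
\begin{equation}\label{e-flow}
\sum_{h\succeq g}x(h)z_r(h)\le x(g)\qquad\text{for every request $r$ and history $g$.}
\end{equation}
\end{itemize}
Its {\em value} is $\sum_{r,h}w_rx(h)z_r(h)$. It defines a random labeling from the top down: given history $h$ at a node, its children are labeled independently, an extension $h'$ having probability $x(h')/x(h)$. Let $\bh_D$ be the random history at $D$.

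The program (P3) asks for a fractional labeling of maximum value, together with tolls $t(h)\ge0$ that meet the labels' conditions {\em in conditional expectation}. Precisely, put $t_D=t(\bh_D)$. For every $h$ at $D$, the conditions of its last label must hold with each quantity replaced by its expectation given $\bh_D=h$. The last condition in \eqref{e-flat} is imposed in the stronger form
\begin{equation}\label{e-cap}
\E[T(D')\mid \bh_{D'}=h']\le 2^q/H\qquad\text{for every }h'\succeq h\text{ at }D'.
\end{equation}

All these constraints are linear in the variables $x(h)$, $x(h)t(h)$ and $x(h)z_r(h)$. Staircases are paths in an acyclic digraph whose vertices are triples $(q,f_q,\text{direction})$, plus a source and a sink. Whether $(j,q)$ is covered depends only on the arc leaving level $q$, so $x(h)\mu_h$ can be represented by a flow of value $x(h)$. Each node has at most $Q^H\le(bm')^5$ histories. Hence (P3) is a linear program of polynomial size.

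\begin{algorithm}[ht]
\caption{Non-single-minded highway pricing with unlimited supply}\label{a-main}
\begin{algorithmic}[1]
\STATE Solve \eqref{P2} and round it by Lemma~\ref{l-local}. Use its dual to delete requests and stretch the path.
\STATE For each $\rho$ and each of the two kinds of labels, solve (P3) on $\T_\rho$ and perform steps 3 and 4.
\STATE Sample the labels from the top down, and select a choice at each node by Lemma~\ref{l-round}.
\STATE Start with $p=0$. A flat node $D$ adds $t(\bh_D)$ to the price of $e_D$. A stair node adds $2^q$ to the price of each edge $f_q$ of its staircase. Under the prices $p/96$, give each customer the most expensive interval she can afford.
\STATE Return the best solution found.
\end{algorithmic}
\end{algorithm}

\paragraph{Analysis.}
If $W\ge\OPT/16$, step 1 is a constant-factor approximation. So assume $W<\OPT/16$. We first show that short regions hold little weight.

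\begin{lemma}\label{l-balance}
For every interval $R$, the requests with an acceptable interval inside $R$ have weight at most $LG\cdot\OPT\cdot|R|/m'$. Consequently, if each node other than the root marks $O(\lambda)$ of its children, the requests with an acceptable interval inside a marked node have weight $O(\OPT/\lambda)$.
\end{lemma}
\begin{proof}
Let $R_0$ consist of the original edges lying wholly in $R$. By \eqref{e-dual}, the undeleted requests reached by $(e,O,q)$ weigh at most $2\gamma(O)$. Summing over all levels and all pieces of the bisection of $R_0$ bounds the weight in question by $2LG\gamma(R_0)$. Also $\gamma(R_0)\le W|R|/(bm)\le4W|R|/m'$, which gives the first statement. The marked nodes have total length $O(\lambda Hm'/b)$, and $LG\lambda H/b=O(1/\lambda)$.
\end{proof}

\begin{lemma}\label{l-struct}
For some $\rho$ and some kind of labels, (P3) has value $\Omega(\OPT/\log^2\lambda)$.
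\end{lemma}
\begin{proof}
Fix an optimal solution with prices $p^*$. A customer $j$ who pays at least $1$ defines a request $r=(j,q)$ with an acceptable interval $I_r$ such that $2^q\le p^*(I_r)<2^{q+1}$. The other customers pay at most $n\le\OPT/4$ in total, so these requests weigh at least $3\OPT/8$. The deleted ones weigh at most $2\sum_j\delta_j\le\OPT/8$. We thin out the rest in three steps.

First, assign $r$ to the smallest dyadic interval $D\supseteq I_r$. Then $|D|\ge b$, and $I_r$ meets both halves of $D$. For the best $\rho$, keep the requests assigned to nodes of $\T_\rho$.

Second, let $\bar q_D$ be the highest level now assigned to $D$, so that $p^*(D)\ge2^{\bar q_D}$. The {\em drop} of a level-$q$ request at $D$ is $\bar q_D-q$. Put $d_0=2\lceil\log 8H\rceil$. The possible drops are covered by $O(\log\lambda)$ classes: the single values below $d_0$, and ranges $[\Delta,3\Delta/2]$ with integers $\Delta\ge d_0$. Keep the heaviest class, the same one at all nodes.

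Third, the part of $I_r$ in one of the halves of $D$ has price at least $2^{q-1}$. Fix such a part and call it the {\em heavy part}. At each node, group the requests by the side of the heavy part and the parity of the level, and keep the heaviest group.

The remaining weight is $\Omega(\OPT/\log^2\lambda)$. For a node $D$ with remaining requests, let $C^*$ and $O^*$ be the intersection and the union of their intervals. Both contain $e_D$. Since $O^*$ is the union of two of these intervals, $p^*(O^*)<2^{q+2}$, where $q$ is the highest remaining level at $D$. Mark the children that contain an end edge of $C^*$ or $O^*$. If the class of drops is a single value, also mark the children $D'\sse C^*$ with $p^*(D')>2^q/H$. There are fewer than $2H$ of these.

Call $D$ {\em active} if it has remaining requests and neither it nor an ancestor is marked. By Lemma~\ref{l-balance}, the requests of active nodes still weigh $\Omega(\OPT/\log^2\lambda)$. Make all other nodes idle, so that $T$ vanishes on marked nodes. For an active node, let $C$ be the block of children inside $C^*$, and $O$ the block of children meeting $O^*$. Every unmarked child in $O$ lies inside $O^*$.

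{\em Case 1: the class is a single value.} All requests of $D$ have one level $q$, and the label $(q,C,O)$ covers them. Going up the tree, set $t_D=p^*(C^*)-T(C)$ at active nodes. We claim that $t_D\geq 0$ and $T(D)\le p^*(D)$ at all nodes. Indeed, by induction $T(C)\le p^*(C^*)$, and every unmarked child outside $C$ is disjoint from $C^*$. For the same reason, $t_D+T(O)\le p^*(O^*)<2^{q+2}$. Next, $t_D+T(C)=p^*(C^*)\ge2^{q-1}$, because $C^*$ contains the shortest heavy part. The last condition of \eqref{e-flat} holds because the expensive children in $C$ are marked.

{\em Case 2: the class is $[\Delta,3\Delta/2]$.} Give $D$ the label $(q^-,q^+,O)$, where $q^+=\bar q_D-\Delta$ and $q^-=\max\{0,\bar q_D-\lfloor3\Delta/2\rfloor\}$. Every active node $D'$ then has toll $2^{\bar q_{D'}-\Delta+1}\le2^{1-\Delta}p^*(D')$. Summing over at most $H$ depths gives
\[
T(O)\le H2^{1-\Delta}p^*(O^*)\le 8H\,2^{q^+-\Delta}\le2^{q^+-\Delta/2}\le2^{q^-},
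\]
so \eqref{e-stair} holds. For each level $q$ present at $D$, let $f_q$ be the outer edge of the shortest heavy part of that level. If $q'>q$ is also present, then $q'\ge q+2$. A level-$q$ heavy part has price below $2^{q+1}\le2^{q'-1}$, so it is strictly shorter than every level-$q'$ heavy part. Thus the $f_q$ form a staircase that covers all requests of $D$.

In both cases we obtain an integral solution of (P3) by crediting each request only at its own node.
\end{proof}

The next lemma is the heart of the analysis. It holds for any tree, labels and choices, and is proved in Appendix~\ref{s-app}.

\begin{lemma}\label{l-round}
Consider a fractional labeling of value $Z$ on a tree of depth at most $H$, with at most $Q$ labels per node and one label at the root. Suppose each choice at $D$ covers weight at most $U_D$, and let $0<\eta\le1/2$. After the labels are sampled, each node can select a choice for its label in polynomial time, using only its own history and private randomness, so that the expected weight of the covered requests is at least
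\[
\Bigl(Z-4Q\eta\sum_DU_D\Bigr)\Big/O\bigl(\log^2(H/\eta)\bigr).
\]
\end{lemma}

Call a request $r$ {\em satisfied} if it has an acceptable interval $I$ with $w_r/4\le p(I)\le96w_r$, where $p$ is computed in step 4.

\begin{lemma}\label{l-price}
The expected satisfied weight is at least $\frac1{24}$ of the expected covered weight, minus $O(\OPT/\lambda)$.
\end{lemma}
\begin{proof}
Let $r=(j,q)$. Reveal labels and choices one depth at a time until some node $D$ covers $r$, say by the interval $I$. The labels below $D$ are still distributed as they are given $\bh_D$. Let $p'(I)$ be the price put on $I$ by $D$ and its descendants. We show that $2^q/4\le p'(I)\le96\cdot2^q$ with conditional probability at least $1/24$.

With stair labels, each node adds at most its toll, so $2^q\le p'(I)\le2^{q+1}+T(O)$. As $\E[T(O)]\le2^q$, Markov's inequality suffices.

With flat labels, $Y:=t_D+T(C)\le p'(I)\le t_D+T(O)$ and $\E[Y]\ge2^{q-1}$. Consider the martingale of conditional expectations of $Y$ as further depths are revealed. Nodes of one depth are conditionally independent. By \eqref{e-cap}, the increment at one depth therefore has variance at most
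\[
\sum_{D'}\E\bigl[\E[T(D')\mid\bh_{D'}]^2\bigr]\le\frac{2^q}{H}\sum_{D'}\E[T(D')]\le\frac{2^q}{H}\E[Y],
\]
where $D'$ ranges over the nodes of that depth in or below $C$. Hence $\E[Y^2]\le\E[Y]^2+2^q\E[Y]\le3\E[Y]^2$. The Paley--Zygmund inequality gives $\Pr[Y\ge\E[Y]/2]\ge1/12$, and Markov's inequality gives $\Pr[t_D+T(O)>96\cdot2^q]\le1/24$. This proves the assertion.

Finally, $p(I)\ne p'(I)$ only if a proper ancestor of $D$ prices an edge of $I$. Let each node mark the at most $L$ children containing an edge that it prices. Then such an $I$ lies inside a marked node. By Lemma~\ref{l-balance}, the affected requests weigh $O(\OPT/\lambda)$ in every outcome.
\end{proof}

\begin{theorem}\label{t-unlim}
Algorithm~\ref{a-main} is an $O((\log\log N)^4)$-approximation for unlimited supply.
\end{theorem}
\begin{proof}
By Lemma~\ref{l-balance} we can take $\sum_DU_D\le LGH\cdot\OPT$. With $\eta=b^{-6}$, the additive loss in Lemma~\ref{l-round} is $O(\OPT/\lambda^2)$, and $\log(H/\eta)=O(\log\lambda)$. By Lemmas~\ref{l-struct}--\ref{l-price}, some iteration of step 2 has expected satisfied weight $\Omega(\OPT/\log^4\lambda)$. Under the prices $p/96$, a customer can afford the interval of her heaviest satisfied request $r$, and pays at least $w_r/384$. All her satisfied requests together weigh less than $2w_r$.
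\end{proof}

\section{Extension to limited supply}\label{s-supply}

Call a set $J$ of options {\em safe} if, for every item $e$, at most $c_e$ customers have an option in $J$ containing $e$. When only the options of a safe set are used, supplies can be ignored. We first find a safe set that suits a given fractional allocation, and then remove the need to know the allocation. In the setting of Theorem~\ref{t-red}(ii), $I_o$ denotes an arbitrary bundle. On a path we first delete the options of value below $1$, which loses at most $\OPT/4$.

\begin{lemma}\label{l-safe}
Given $x$ feasible for \eqref{P1}, we can compute a safe set $J$ deterministically, and a random feasible solution of expected profit $\Pi$, such that $\sum_{o\notin J}v_ox_o\le\kappa\Pi$. Here $\kappa=O(\log\lambda)$ on a path, and $\kappa=O(\alpha\log2k)$ for $k$-minded customers.
\end{lemma}
\begin{proof}
On a path let $u=x$ and $K=\lceil\log 2LG\rceil$. For $k$-minded customers let $u_o=\max\{x_o,1/k\}$ and $K=\lceil\log k\rceil$. In both cases $u\ge x$, and $u$ sums to at most $2$ for each customer. We construct several solutions and return the best.

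Start with $J=\emptyset$, and let $A_0$ contain all options. In round $t=0,\dots,K$, let $c^t$ be the supply left if all options of $J$ are sold, and solve
\[
\max\sum_{o\in A_t}v_oa_o\quad\text{s.t.}\quad \load(a)\le c^t,\qquad 0\le a_o\le\min\{1,2^tu_o\}\quad(o\in A_t).
\]
Let $y$ be optimal dual values of the supply constraints. {\em Evict} the options with $v_o\le y(I_o)$. By complementary slackness, every other option of $A_t$ has $a_o=\min\{1,2^tu_o\}$. Move those with $a_o=1$ to $J$, and let the rest form $A_{t+1}$. Then $c^{t+1}\ge0$, and the invariant
\begin{equation}\label{e-inv}
\load(x|_{A_t})\le2^{1-t}c^t
\end{equation}
holds for $t=0,\dots,K+1$.

By \eqref{e-inv}, the options evicted in round $t$ satisfy $\sum v_ox_o\le2^{1-t}\sum_ec^t_ey_e$. Complementary slackness also gives $\sum_oa_oy(I_o)=\sum_ec^t_ey_e$, and $y(I_o)\le v_o$ whenever $a_o>0$. The vector $a/2^{t+1}$ is feasible for \eqref{P1}. Rounding it by Lemma~\ref{l-efs} and charging the prices $y$ earns at least $2^{-t-1}\sum_ec^t_ey_e/\alpha$. So all evicted options together contribute at most $4\alpha(K+1)\Pi$.

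For $k$-minded customers $A_{K+1}$ is empty, and we are done. On a path, put $\theta=2^{-K}$, so that $\load(x|_{A_{K+1}})\le\theta c^{K+1}$. Group the options of $A_{K+1}$ by customer, by piece $D$ of the bisection of the path, and by $q=\lfloor\log v_o\rfloor$. An option $o$ in a group $\Gamma$ is {\em common} if $\load_e(x|_\Gamma)\ge\theta$ for all $e\in I_o$, and {\em rare} otherwise. At most $c_e^{K+1}$ groups have load at least $\theta$ on $e$. So we add the common options to $J$, and $J$ is safe.

All options of a group contain the center of $D$. On each side of the center, including the center itself, take the nearest edge, if any, where the group's load is below $\theta$. Every rare option contains one of these two edges, so the rare options of a group have total $x$-value below $2\theta$. For each pair $(D,q)$, the restriction of $x/(2\theta)$ to its rare options is therefore feasible for \eqref{P1}. Round it by Lemma~\ref{l-efs} and price the center of $D$ at $2^q$. Give this local solution weight $2\theta$. Each edge receives weight at most $2\theta LG\le1$, and each customer at most the sum of her $x$-values. Lemma~\ref{l-local} now shows that the rare options contribute at most $16\alpha\Pi$.
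\end{proof}

\begin{proof}[Proof of Theorems~\ref{t-red} and~\ref{t-alg}]
Let $d$ be the number of options. We use online gradient ascent with lazy projection~\cite{Z03}. It picks points $x^1,\dots,x^M$ of \eqref{P1} in polynomial time, seeing a vector $g^i\in[0,V]^d$ after picking $x^i$. It guarantees $\sum_ig^i\cdot x^*\le\sum_ig^i\cdot x^i+O(dV\sqrt M)$ for every feasible $x^*$.

Apply Lemma~\ref{l-safe} to $x^i$ to get $J_i$. Let $g^i_o=v_o$ for $o\notin J_i$, and $g^i_o=0$ otherwise. Let $\Pi$ be the largest expected profit given by these calls, and let $x^*$ be the allocation of an optimal solution. For a suitable $M=O(d^2)$, some $i$ has
\[
g^i\cdot x^*\le\kappa\Pi+V/2\le\kappa\Pi+\OPT/2 .
\]
The optimal solution thus earns at least $\OPT/2-\kappa\Pi$ from options in $J_i$. Run the unlimited-supply algorithm on every $J_i$. Its outputs are feasible because the sets are safe. The best solution found has expected profit at least
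\[
\max\{\Pi,\ (\OPT/2-\kappa\Pi)/\beta\}\ge\frac{\OPT}{2(\beta+\kappa)}.
\]
This proves Theorem~\ref{t-red}. Part (i) and Theorem~\ref{t-unlim} give Theorem~\ref{t-alg}.
\end{proof}

\section{Hardness of the non-single-minded highway problem}\label{s-hard}

We prove Theorem~\ref{t-hard}; notation is local to this section. In the instances we build, the seller answers $h$ nested questions about a constraint system, and the answers are encoded in the price per unit length. This density can rarely increase from an interval to a subinterval. We arrange that an answer can then seldom be revised after the next question is seen. A seller who cannot revise answers serves only an $O(1/h)$ fraction of the customers, unless the system is nearly satisfiable.

\paragraph{The constraint system.}
There are constants $d$ and $\epsilon_0>0$ such that, for graphs of maximum degree $d$, it is NP-hard to distinguish $3$-colorable graphs from those in which every $3$-coloring leaves an $\epsilon_0$ fraction of the edges monochromatic~\cite{P94,FHKS02}. Take such a graph without isolated vertices. Let $U$ contain a variable with values in $\{1,2,3\}$ for each vertex and each edge. A {\em literal} $(u,a)$ says that $u$ has value $a$, and a {\em clause} is a disjunction of three literals.

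For each edge $e=uv$ and each $a$, include the clause $\{(u,a),(v,a),(e,a)\}$. Add copies of the trivial clauses $\{(u,1),(u,2),(u,3)\}$ until every literal occurs exactly $d$ times. A uniformly random clause then contains each literal with probability $1/|U|$. In the YES case some assignment satisfies all clauses: give each edge the color missing at its ends. In the NO case every assignment falsifies at least an $\epsilon=\epsilon_0/(3d)$ fraction of them.

\paragraph{The instance.}
Fix $h\ge2$, and put $B=6h^2$, $Q=(3B)^h$ and $M=h^2Q^3$. A {\em time} is a string $\ell=(\ell_1,\dots,\ell_h)\in[B]^h$. A {\em type} of time $\ell$ is a string
\[
\tau=(\ell_1,a_1,\ell_2,a_2,\dots,\ell_h,a_h),\qquad a_i\in\{1,2,3\}.
\]
Order times and types lexicographically, and identify each type with its rank in $[Q]$.

We build a rooted tree level by level, going through the times in order. At time $\ell$, for $i=1,\dots,h$ in turn, if $\ell$ is the first time with prefix $(\ell_1,\dots,\ell_i)$, we add the {\em question level} of this prefix. This gives every current leaf one child for each $u\in U$. We then add $Q$ {\em padding levels}, each giving every current leaf $M$ children. For a type $\tau$ of time $\ell$, the nodes of the $(Q+1-\tau)$-th of these padding levels are said to have type $\tau$.

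Let $\mu(v)$ be the fraction of the final leaves that lie below $v$. For a node $v$ of type $\tau$ and time $\ell$, the number
\[
b_\ell:=\mu(v)M^{-\tau}
\]
depends only on $\ell$. The edges of the highway are the nodes of the tree in preorder, so the subtree of $v$ is an interval $I_v$.

A random customer is generated as follows. Pick a uniform time $\ell$. A {\em walker} goes from the root to a leaf, choosing uniformly random children, except at the question levels of the $h$ prefixes of $\ell$. At the $i$-th of these, which we call {\em question $i$}, it draws a uniform clause and splits into three independent walkers. The walker for the literal $(u,a)$ moves to child $u$ and records $a_i=a$. Each of the $3^h$ final walkers has thus recorded a type of time $\ell$. Its {\em target} is the node of that type on its path. The customer has value $b_\ell$ for $I_v$ if $v$ is a target, and value $0$ for all other intervals. Since all literals are equally frequent, we have:
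\begin{itemize}
\item[$(*)$] Given $\ell$, for every type $\tau$ of time $\ell$ and every leaf $\omega$, the expected number of walkers that record $\tau$ and end at $\omega$ is $\mu(\omega)$.
\end{itemize}
The instance contains each possible customer with multiplicity proportional to her probability divided by $b_\ell$. After normalization, the profit is $\E[\text{payment}/b_\ell]$. The tree has $h^{O(h)}$ levels, so after clearing denominators $N\le|U|^{h^{O(h)}}$. The construction takes time of the same form.

\begin{lemma}
In the YES case, profit $1$ is achievable.
\end{lemma}
\begin{proof}
Fix a satisfying assignment. Select a node of type $(\ell_1,a_1,\dots,\ell_h,a_h)$ if, for every $i$, the variable on its path at the question level of $(\ell_1,\dots,\ell_i)$ has value $a_i$. Each root-leaf path has exactly one selected node per time. Their types increase, because two times that first differ in position $i$ share $a_1,\dots,a_{i-1}$.

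For a selected $v$ of type $\tau$ and time $\ell$, the selected nodes of the next time below $v$ therefore have total budget at most $\mu(v)M^{-\tau}=b_\ell$. Price the edge $v$ at $b_\ell$ minus this total, and price unselected edges at $0$. Then $p(I_v)=b_\ell$ for every selected $v$. Each customer has a walker that follows only true literals, and its target is selected.
\end{proof}

\begin{lemma}
In the NO case, every pricing has profit at most $(3+1/\epsilon)/h$.
\end{lemma}
\begin{proof}
Call a typed node $v$ of time $\ell$ {\em live} if $b_\ell/h\le p(I_v)\le b_\ell$. The profit is at most $1/h$ plus the probability that some target is live.

{\em Types increase along most paths.} Call a leaf {\em bad} if its path has a live node of type $\tau$ above a live node of type $\tau'<\tau$, and {\em good} otherwise. Fix a live $v$ of type $\tau$ and a type $\tau'<\tau$. The live nodes $v'$ of type $\tau'$ below $v$ have disjoint subtrees, each of price at least $\mu(v')M^{1-\tau}/h$. Since $p(I_v)\le\mu(v)M^{-\tau}$, their total measure is at most $h\mu(v)/M$. So the bad leaves have measure at most $Q^2h/M$. By $(*)$, some walker ends at a bad leaf with probability at most $3^hQ^2h/M\le1/h$.

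{\em Answers are seldom revised.} Fix a good leaf. The live types increase along its path. There is at most one per time, since within a time the deeper nodes have smaller types. Let $N_i$ be the number of distinct {\em $i$-prefixes} $(\ell_1,a_1,\dots,\ell_i,a_i)$ among them. Both the $(i-1)$-prefix and $(\ell_1,\dots,\ell_i)$ are nondecreasing along the path, so $N_i\le3(N_{i-1}+B^i)$. As $N_0\le1$, induction gives $N_i\le6B^i$.

For $i<h$, call a live node of time $\ell$ {\em $i$-inherited} if the last live node on its path above the question level of $(\ell_1,\dots,\ell_{i+1})$ exists and has the same $i$-prefix. If it is not $i$-inherited, then by monotonicity its $i$-prefix first occurs at a time with prefix $(\ell_1,\dots,\ell_{i+1})$. This can happen for at most $N_i$ of the $B^{i+1}$ such prefixes. So the fraction of times with a live node that is not $i$-inherited for some $i$ is at most $6h/B=1/h$. By $(*)$, the probability that some walker ends at a good leaf and has such a target is at most $1/h$.

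{\em Unrevised answers rarely succeed.} Fix $\ell$. For a walker and $i<h$, let $A_i$ be the entry $a_i$ in the type of the last live node on its path above question $i+1$, or $1$ if there is none. In the only remaining case, some walker has recorded $a_i=A_i$ for all $i<h$.

Let $s_i$ be the maximum, over the positions of a walker just before question $i$, of the probability that one of its descendants records $a_{i'}=A_{i'}$ for all $i\le i'<h$. Thus $s_h=1$. Fix such a position with $i<h$, and follow the three new walkers until just before question $i+1$. Let $X$ be the number of them with $a_i=A_i$. Given the clause, their answers $A_i$ are independent, and the law of each depends only on the variable of its literal, not on the value. Hence $\E[X]=1$.

Drawing one answer independently for each variable gives a random assignment, which falsifies at least an $\epsilon$ fraction of the clauses. These clauses are nontrivial and so have three distinct variables. Therefore $\Pr[X=0]\ge\epsilon$, and $\E[(X-1)^+]=\Pr[X=0]\ge\epsilon$. With $s=s_{i+1}$, the success probability from this position is at most
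\[
\E[1-(1-s)^X]\le\E[sX-s^2(X-1)^+]\le s-\epsilon s^2 .
\]
So $1/s_i\ge1/s_{i+1}+\epsilon$, and $s_1\le1/(\epsilon h)$. Adding the four terms proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-hard}]
The two lemmas give a gap of $\Omega(h)$, and each customer has positive value for at most $3^h$ intervals. For (i), take $h=\lfloor\log_3k\rfloor$; the reduction is polynomial. For (ii), take $h=\lfloor\log\log|U|/\log\log\log|U|\rfloor$. Then $|U|\le N\le2^{\mathrm{polylog}|U|}$ and $h=\Theta(\log\log N/\log\log\log N)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l-round}}\label{s-app}

The idea is to split each history into a few phases, within each of which little is learned about the last label. A node resamples its history from the start of a random phase. For a given request, we count only the resampling at the first phase in which that request's LP mass branches heavily. Earlier phases contribute little variance because they branch little. Later phases contribute little because the mass is by then thinly spread.

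We consider only histories with $x(h)>0$. Write $|h|$ for the depth of $h$, $|u|$ for the depth of a node $u$, and $h|_s$ for the prefix of $h$ of depth $s$. Put $R=\lceil\log(1/\eta)\rceil$ and $B=\ln(H^2/\eta)$.

\paragraph{Checkpoints.}
Fix a node $D$ and a label $\pi$. For a history $g$ at $D$ or at an ancestor of $D$, let
\[
a(g)=\Pr[D\text{ gets label }\pi\mid g].
\]
When $a(g)>0$, let $\Pr_g$ and $\E_g$ refer to $\bh=\bh_D$ conditioned on both the prefix $g$ and the label $\pi$. Under this law a prefix $k$ is extended to $k'$ with probability $x(k')a(k')/(x(k)a(k))$. Hence $1/a(\bh|_s)$ is a supermartingale, and so is its square root. Let $\nx(g)$ be the smallest $s$ with $|g|<s\le|D|$ and
\[
\E_g\Bigl[\sqrt{a(g)/a(\bh|_s)}\Bigr]<\tfrac12,
\]
or $|D|+1$ if there is none. The {\em checkpoints} of a history $h$ at $D$ with last label $\pi$ are $g_0=h|_0$ and $g_{i+1}=h|_{\nx(g_i)}$, for as long as $\nx(g_i)\le|D|$. For given $D$ and $\pi$, whether a prefix $g$ is the $i$-th checkpoint depends only on $g$.

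Say that $h$ is {\em calm after $g$} if $a(h|_s)\le16a(g)$ for all $|g|\le s<\nx(g)$. Say that $h$ is {\em typical} if it has at most $R$ checkpoints and $a(h|_s)\ge\eta$ for all $s$. For each history, these notions refer to its own node and last label.

\begin{claim}\label{c-check}
(i) $\Pr_g[\bh\text{ is calm after }g]\ge1/16$. (ii) $\Pr[\bh_D\text{ is not typical}]\le2Q\eta$.
\end{claim}
\begin{proof}
(i) Let $Y=\sqrt{a(g)/a(\bh|_{\nx(g)-1})}$. Then $\E_g[Y]\ge1/2$ and $\E_g[Y^2]\le1$. Stopping at the first violation of calmness shows that the outcomes that are not calm contribute at most $1/4$ to $\E_g[Y]$. By Cauchy--Schwarz, the calm ones contribute at most $\sqrt{\Pr_g[\text{calm}]}$.

(ii) Fix $\pi$. Stopping at the first prefix with $a<\eta$ shows that the probability of seeing such a prefix and then the label $\pi$ is at most $\eta$. By the definition of $\nx$,
\[
\E_{g_0}\bigl[a(g_R)^{-1/2}\,\mathbf 1\{g_R\text{ exists}\}\bigr]\le2^{-R}a(g_0)^{-1/2}.
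\]
Since $a\le1$, the probability that the label is $\pi$ and $g_R$ exists is at most $2^{-R}a(g_0)^{1/2}\le\eta$. Now sum over $\pi$.
\end{proof}

\paragraph{The rule.}
Node $D$ picks $i\in\{0,\dots,R-1\}$ uniformly. If $\bh_D$ has no checkpoint $g_i$, it makes the empty choice. Otherwise it draws a {\em substitute} history $h$ from $\Pr_{g_i}$ and takes a choice from $\mu_h$. The substitute has the same last label as $\bh_D$, so the choice is allowed. No label is changed. To run the rule in polynomial time, it suffices to compute the expectations defining $\nx$ from above within $1/8$. This replaces $1/16$ by $1/64$ in Claim~\ref{c-check}(i) and affects only constants.

\paragraph{Anchors.}
Fix a request $r$ and put $\nu(h)=x(h)z_r(h)$. Let $f=\sum_h\nu(h)$, and let $f^\circ$ be the same sum over typical histories. Let $F(g)=\sum_{h\succeq g}\nu(h)/x(g)$, which is at most $1$ by \eqref{e-flow}. For a node $c$ strictly below the node of $g$, let $F(g,c)$ be the part of this sum that comes from the subtree of $c$. The {\em side mass} of $h$ at depth $s<|h|$ is
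\[
\sigma_s(h)=F(h|_s)-F(h|_s,c),\qquad\text{where $c$ is the node of }h|_{s+1}.
\]
{\em Phase $i$} of $h$ consists of the depths $s<|h|$ with $|g_i|\le s<\nx(g_i)$. For typical $h$, let $i(h)$ be the first phase with total side mass at least $B$, or the last phase if there is none. Call $g_{i(h)}$ the {\em anchor} of $h$. The side masses at depths smaller than that of the anchor sum to at most $RB$.

\begin{claim}\label{c-thin}
Fix $g$ and a node $c$ strictly below its node. The histories $h\succeq g$ in the subtree of $c$ with $\sum_{|g|\le s<|c|}\sigma_s(h)\ge B$ have total $\nu$-value at most $e^{-B}x(g)$.
\end{claim}
\begin{proof}
Sample $\bh=\bh_c$ conditioned only on $g$. Given $\bh|_s$, the side mass $\sigma_s=\sigma_s(\bh)$ is determined, and the expectation of $F(\bh|_{s+1})$ is $F(\bh|_s)-\sigma_s$. Since $F\le1$, this is at most $F(\bh|_s)e^{-\sigma_s}$. Therefore $\E[F(\bh)\exp(\sum_{|g|\le s<|c|}\sigma_s)]\le F(g)\le1$, which gives the claim.
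\end{proof}

\paragraph{The first moment.}
For a typical $h$ at $D$ with anchor $g$, let $\xi_h$ indicate that all of the following occur:
\begin{itemize}
\item $D$ picks the index $i(h)$ and the substitute $h$;
\item the actual history $\bh_D$ is calm after $g$;
\item the choice of $D$ covers $r$, and an additional private coin succeeds. The coin is biased so that, given the substitute $h$, this item has probability exactly $z_r(h)$.
\end{itemize}
With $\pi$ the last label of $h$, we have
\begin{equation}\label{e-xi}
\E[\xi_h\mid\text{all labels}]=\frac{\nu(h)}{R\,x(g)a(g)}\cdot\mathbf 1\{g\preceq\bh_D,\ D\text{ has label }\pi,\ \bh_D\text{ is calm after }g\}.
\end{equation}
Claim~\ref{c-check}(i) gives $\nu(h)/(16R)\le\E[\xi_h]\le\nu(h)/R$. So $X=\sum_h\xi_h$ satisfies $f^\circ/(16R)\le\E[X]\le f/R$, and $r$ is covered whenever $X>0$.

\paragraph{The second moment.}
At most one $\xi_h$ is nonzero at each node. Consider typical $h,h'$ at distinct nodes $D,D'$, with anchors $g,g'$. Let $u$ be the lowest common ancestor of $D$ and $D'$, possibly one of them. Given $\bh_u$, the variables $\xi_h$ and $\xi_{h'}$ are independent.

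{\em Case 1: $|g|,|g'|>|u|$.} The product $\xi_h\xi_{h'}$ vanishes unless $h$ and $h'$ have the same prefix $k$ at $u$ and $\bh_u=k$. By \eqref{e-xi}, $\E[\xi_h\xi_{h'}]\le\nu(h)\nu(h')/(R^2x(k))$. For fixed $h$ and $u$, the sum over $h'$ is at most $\nu(h)\sigma_{|u|}(h)/R^2$. Summing over $|u|<|g|$ and over $h$ gives at most $RB\,f/R^2$.

For the remaining pairs we may assume, at the cost of a factor $2$, that $|g|\le|g'|$ and $|g|\le|u|$. Below, $a$ and $\nx$ refer to the node and last label of $h$. By \eqref{e-xi},
\[
\E[\xi_h\mid\bh_u]\le K\,\frac{\nu(h)}{R\,x(g)}\,\mathbf 1\{g\preceq\bh_u\},\qquad
K=\begin{cases}16&\text{if }|u|<\nx(g),\\ 1/\eta&\text{otherwise.}\end{cases}
\]
Indeed, the label $\pi$ has conditional probability $a(\bh_u)$. If $|u|<\nx(g)$, calmness forces $a(\bh_u)\le16a(g)$, and in any case $a(g)\ge\eta$. Moreover, if $\xi_{h'}=1$ and $g\preceq\bh_u$, then $g$ and $g'$ are both prefixes of $\bh_{D'}$, so $g\preceq g'\preceq h'$. Thus
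\begin{equation}\label{e-pair}
\E[\xi_h\xi_{h'}]\le K\,\frac{\nu(h)\nu(h')}{R^2x(g)}\,\mathbf 1\{g\preceq h'\}.
\end{equation}

{\em Case 2: $|u|<\nx(g)$.} Summing \eqref{e-pair} over $h'$ gives at most $16\nu(h)F(g)/R^2$. The total is at most $16f/R^2$.

{\em Case 3: $|u|\ge\nx(g)$.} Phase $i(h)$ is then not the last phase of $h$, so its side mass is at least $B$. Let $c$ be the node of $h|_{\nx(g)}$. Both $D$ and $D'$ lie in the subtree of $c$, so the sum of \eqref{e-pair} over $h'$ is at most $\nu(h)F(g,c)/(\eta R^2)$. Group the histories $h$ by the pair $(g,c)$ and apply Claim~\ref{c-thin}. The total is at most
\[
\frac{e^{-B}}{\eta R^2}\sum_{g,c}x(g)F(g,c)\le\frac{e^{-B}H^2f}{\eta R^2}=\frac f{R^2},
\]
since each history is counted by at most $H^2$ pairs $(g,c)$.

\paragraph{Conclusion.}
Adding the diagonal terms, $\E[X^2]\le\Gamma f/R^2$, where $\Gamma=R+RB+34=O(\log^2(H/\eta))$. For $f>0$ we obtain
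\[
\Pr[r\text{ is covered}]\ge\frac{\E[X]^2}{\E[X^2]}\ge\frac{(f^\circ)^2}{256\,\Gamma f}\ge\frac{f-2(f-f^\circ)}{256\,\Gamma}.
\]
Multiply by $w_r$ and sum over requests. The terms $w_rf$ sum to $Z$. By Claim~\ref{c-check}(ii), the terms $w_r(f-f^\circ)$ sum to
\[
\sum_{h\text{ not typical}}x(h)\sum_rw_rz_r(h)\le2Q\eta\sum_DU_D .
\]
This proves Lemma~\ref{l-round}. \qed

\end{document}
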